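# The exact Hausdorff gauge in the Caffarelli–Kohn–Nirenberg theorem, and the endpoint estimate for second derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the singular set of a suitable weak solution of the 3D Navier–Stokes equations has zero parabolic Hausdorff measure for the gauge $r\log^2(1/r)$. More generally, this holds for every gauge $h$ with $\int_0 dr/\sqrt{r h(r)}=\infty$. Like the Caffarelli–Kohn–Nirenberg theorem, the result holds for Scheffer's Navier–Stokes inequality, and we show that in this class the integral condition is also necessary. For the equations we further prove the endpoint bound $\nabla^2u\in L^{4/3}_{\rm loc}$, and lower the bound on the box dimension of the singular set to $25/23$.

## 1. Introduction

Let $\mathcal O\subset\mathbb R^3\times\mathbb R$ be open. A pair $(u,p)$ *solves the Navier–Stokes inequality* in $\mathcal O$ if, locally, $u\in L^\infty_tL^2_x$, $\nabla u\in L^2$, $p\in L^{3/2}$, and, in distributions,
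$$\operatorname{div}u=0,\qquad -\Delta p=\partial_i\partial_j(u_iu_j),$$
$$\partial_t|u|^2-\Delta|u|^2+2|\nabla u|^2+\operatorname{div}\big((|u|^2+2p)u\big)\le0. \tag{1.1}$$
It is a *suitable weak solution* if also $\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0$. A point is *regular* if $u$ is essentially bounded near it. The other points form the relatively closed *singular set* $S$.

A solution of the inequality on $\Omega\times(0,T)$, with norms finite up to $T$, remains one when extended by zero to $t\ge T$. Statements about the inequality therefore include the final time.

For $z=(x,t)$ put $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$. These are the balls of the parabolic metric. A *gauge* is a nondecreasing function $h:(0,\infty)\to(0,\infty)$ with $h(0+)=0$ and $h(r)/r$ nonincreasing. Only its values near $0$ matter. Define
$$\mathcal P^h(E)=\lim_{\delta\to0}\ \inf\Big\{\sum_i h(r_i):\ E\subset\bigcup_i Q_{r_i}(z_i),\ r_i\le\delta\Big\}.$$

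### Best previous results

* **Hausdorff measure.** Caffarelli, Kohn and Nirenberg [CKN] proved $\mathcal P^h(S)=0$ for $h(r)=r$. Choe and Lewis [CL] obtained $h=r|\log r|^\alpha$ for $\alpha<3/44$. The best result is due to Lei and Ren [LR]: $h=r|\log r|$, with a remark allowing an extra factor $\log\log|\log r|$.
* **Examples.** For each $\xi<1$, Scheffer [S1, S2] constructed a solution of the inequality with $\dim_HS\ge\xi$. See also [O].
* **Second derivatives.** Constantin [C] obtained $\nabla^2u\in L^{4/3-\varepsilon}$, and Lions [Li] obtained $L^{4/3,\infty}$. Vasseur and Yang [VY] reached $L^{4/3,q}_{\rm loc}$ for $q>4/3$, leaving the endpoint open.
* **Box dimension.** The one-scale criteria of Guevara and Phuc [GP] were followed by a series of bounds on the upper parabolic box dimension of $S$. These include $2400/1903$ [HWZ], $7/6$ [WY] and, most recently, $15/13$ [LCR].

### New results

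**Theorem A.** *Let $h$ be a gauge with*
$$\int_0^1\frac{dr}{\sqrt{r\,h(r)}}=\infty. \tag{1.2}$$
*Then $\mathcal P^h(S)=0$ for every solution of the Navier–Stokes inequality, and in particular for every suitable weak solution.*

Examples are $h=r|\log r|^2$ and $h=r|\log r|^2(\log|\log r|)^2$.

**Theorem B.** *Let $h$ be a gauge for which (1.2) fails, such as $r|\log r|^{2+\varepsilon}$. There are $T_*>0$ and a solution of the Navier–Stokes inequality in $\mathbb R^3\times(0,\infty)$ such that $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $u(\cdot,t)\in C_c^\infty$ for $t<T_*$, and*
$$\mathcal P^h(S\cap\{t=T_*\})>0.$$

Thus (1.2) describes exactly the gauges for which the conclusion of [CKN] holds in the class to which its proof applies.

The next two theorems use the momentum equation.

**Theorem C.** *Every suitable weak solution satisfies $\nabla^2u\in L^{4/3}_{\rm loc}(\mathcal O)$. More generally, the classical derivatives on the regular set satisfy $|\nabla^nu|^{4/(n+1)}\in L^1_{\rm loc}(\mathcal O)$ for all $n\ge2$.*

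**Theorem D.** *For a suitable weak solution, every compact subset of $S$ has upper parabolic box dimension at most $25/23$.*

Theorem B concerns the inequality only. We do not decide whether the equations force Hausdorff dimension below $1$, or box dimension at most $1$.

The following heuristic explains (1.2). Suppose energy $\mathcal E$ is carried by $1/h(r)$ eddies of size $r$. Their Reynolds number is $(\mathcal E h(r)/r)^{1/2}$. In one turnover time, viscosity then lowers $\sqrt{\mathcal E}$ by about $\sqrt{r/h(r)}$. A cascade can survive only if these losses are summable over dyadic $r$.

We use the following theorem of [CKN, Proposition 2]. Its proof needs only the Navier–Stokes inequality (see [S1, O]).

**CKN criterion.** *If $r^{-1}\int_{Q_r(z)}|\nabla u|^2\to0$ as $r\to0$, then $z$ is regular.*

We write $[g]_{x,r}$, or $[g]_r$, for the mean of $g$ over $B_r(x)$. For a matrix field $F$ we put $\mathcal R(F)=(-\Delta)^{-1}\partial_i\partial_jF_{ij}$. Other notation is local to each section.

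## 2. Proof of Theorem A

We start from the observation of [GP] that local energy is at most *quadratic* in $\int(\|u\|_{L^4}^2+\|p\|_{L^2})\,dt$. We prove a version in which the source term is only the oscillation of $u$, and then sum over scales by a Carleson estimate. Summing subquadratic norms of $\nabla u$ over scales is an idea from [CL, LR].

### 2.1. A linear recursion

Fix $z$ with $Q_{5r}(z)\Subset\mathcal O$ and translate it to the origin. With $I_r=(-r^2,r^2)$, define the scale-invariant quantities
$$a(r)^2=\frac1r\operatorname*{ess\,sup}_{I_r}\int_{B_r}|u|^2+\frac1r\int_{Q_{5r}}|\nabla u|^2,\qquad d(r)^3=r^2\int_{I_r}|[u]_r|^4dt,$$
$$P(r)=r^{-3/2}\int_{I_r}\|p-[p]_r\|_{L^2(B_r)}dt,\qquad b(r)=r^{-3/2}\int_{I_r}\|u-[u]_r\|^2_{L^4(B_r)}dt.$$
They are finite. For $P$, this holds because $p-\mathcal R(u\otimes u\,1_{B_{2r}})$ is harmonic in $B_{2r}$.

**Lemma 2.1.** *There are absolute constants $\theta\in(0,1/10]$, $L$ and $C_1$ such that $E=a+d+LP$ satisfies*
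$$E(\theta r)\le\tfrac12E(r)+C_1b(r). \tag{2.1}$$

*Proof.* Take $r=1$ and omit the argument $1$. Let $m=[u]_1$ and $w=u-m$. Constants written $C$ do not depend on $\theta$.

*Pressure.* Let $p_1=\mathcal R(w\otimes w\,1_{B_1})$, so that $\|p_1\|_2\le C\|w\|_{L^4(B_1)}^2$. The function $p_2=p-p_1$ is harmonic in $B_1$, so
$$\|p_2-[p_2]_\theta\|_{L^2(B_\theta)}\le C\theta^{5/2}\|p_2-[p]_1\|_{L^2(B_1)}.$$
Hence
$$P(\theta)\le C\theta P+C_\theta b. \tag{2.2}$$

*Mean velocity.* We have $|[u]_\theta|\le|m|+C_\theta\|w\|_{L^2(B_1)}$ and $\int\|w\|_{L^2(B_1)}^4dt\le Ca^2b$. Hence
$$d(\theta)^3\le8\theta^2d^3+C_\theta a^2b. \tag{2.3}$$

*Energy.* Let $\Gamma$ be the heat kernel, and let $0\le\chi\in C_c^\infty(Q_1)$ equal $1$ on $Q_{1/2}$. For $t\le25\theta^2$ put
$$\phi=\theta^2\chi(x,t)\,\Gamma(x,26\theta^2-t).$$
Then $\phi\ge c/\theta$ on $Q_{5\theta}$, $|\phi_t+\Delta\phi|\le C\theta^2$, and $\phi+|\nabla\phi|\le C_\theta$.

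Test (1.1) with $\phi$. Since $\operatorname{div}u=0$, we may subtract $|m|^2+2[p]_1$ from $|u|^2+2p$. Also
$$\big||u|^2-|m|^2\big|\,|u|\le2|m|^2|w|+(2|m|+|u|)|w|^2.$$
Hölder's inequality now gives
$$a(\theta)^2\le C\theta^2a^2+C_\theta\big(d^{3/2}b^{1/2}+ab+aP\big). \tag{2.4}$$

Take roots in (2.3) and (2.4) and apply Young's inequality:
$$a(\theta)+d(\theta)\le C\theta^{2/3}(a+d)+C'_\theta(P+b).$$
Choose $\theta$ so that $C\theta^{2/3}\le1/4$ here and $C\theta\le1/4$ in (2.2). Then take $L=4C'_\theta$. ∎

Let $d\nu=|\nabla u|^2dx\,dt$ and $r_k=\theta^kr_0$.

**Lemma 2.2.** *Let $z\in S$ and $Q_{5r_0}(z)\Subset\mathcal O$. Put $\xi_k(z)=b(r_k)\sqrt{r_k/\nu(Q_{5r_k}(z))}$. Then*
$$\inf_n\sum_{k<n}\big(C_1\xi_k(z)-\tfrac12\big)>-\infty.$$

*Proof.* The denominators are positive by the CKN criterion. Write $E_k=E(r_k)$. The Sobolev–Poincaré inequality gives $b\le Ca^2$, so $E_{k+1}\le\frac12E_k+CE_k^2$.

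If some $E_k$ were smaller than $\varepsilon_*=1/(4C)$, the sequence would tend to $0$ and $z$ would be regular. Hence $E_k\ge\varepsilon_*$ for all $k$.

Since $b(r_k)/E_k\le\xi_k$ and $\log s\le s-1$, (2.1) yields
$$\log(E_{k+1}/E_k)\le C_1\xi_k-\tfrac12.$$
The sums in the statement are therefore at least $\log(\varepsilon_*/E_0)$. ∎

### 2.2. Summation over scales

We use Carleson's embedding theorem [St, Ch. II, §2]. If a measure $\sigma$ on $\mathbb R^3\times(0,\infty)$ satisfies $\sigma(B_R(y)\times(0,R])\le\kappa R^3$ for all $y,R$, then for $g\ge0$ and $q>1$,
$$\int[g]_{x,r}^q\,d\sigma(x,r)\le C_q\kappa\int g^q.$$

**Lemma 2.3.** *Let $0\le f\in L^2(\mathbb R^4)$ and $d\nu=f^2dx\,dt$. Let $h$ be any gauge, and let $\mu$ be a finite measure with $\mu(Q_r(z))\le h(r)$ for all $z,r$. For $z=(x,t)$ put*
$$\Phi_k(z)=r_k^3\int_{|s-t|<r_k^2}\big[f(\cdot,s)^{12/7}\big]_{x,r_k}^{7/6}\,ds.$$
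*Then, with the convention $0/0=0$,*
$$\sum_{k\ge0}\int\frac{\Phi_k(z)}{\sqrt{\nu(Q_{5r_k}(z))\,h(r_k)}}\,d\mu(z)<\infty.$$

*Proof.* For $i\ge0$ and $j\in\mathbb Z$, let $\mathcal F_{ij}$ be the set of pairs $(z,k)$ with
$$2^{-i-1}<\frac{\mu(Q_{r_k}(z))}{h(r_k)}\le2^{-i},\qquad 2^{j-1}<\frac{\nu(Q_{5r_k}(z))}{\mu(Q_{r_k}(z))}\le2^j.$$
These classes contain all nonzero terms with $z\in\operatorname{supp}\mu$. Let $U_{ij}$ be the union of the cylinders $Q_{r_k}(z)$ with $(z,k)\in\mathcal F_{ij}$. By the $5r$-covering lemma,
$$\nu(U_{ij})\le\min(\|\nu\|,2^j\|\mu\|). \tag{2.5}$$

Fix $i$, $j$ and a time $s$. Define a measure on $\mathbb R^3\times(0,\infty)$ by
$$\sigma_s=\sum_k\frac{r_k^3}{h(r_k)}\int 1_{\mathcal F_{ij}}(z,k)\,1_{\{|s-t|<r_k^2\}}\,\delta_{(x,r_k)}\,d\mu(z).$$
To estimate its Carleson constant, take $r_k\le R$ and consider
$$Z_k=\{z=(x,t):\ x\in B_R(y),\ |s-t|<r_k^2,\ (z,k)\in\mathcal F_{ij}\}.$$
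Since $Z_k\subset Q_R(y,s)$, we have $\mu(Z_k)\le h(R)\le(R/r_k)h(r_k)$.

A maximal $r_k$-separated subset of $Z_k$ has at most $C(R/r_k)^3$ points, and the cylinders of radius $r_k$ about them cover $Z_k$. So we also have $\mu(Z_k)\le C(R/r_k)^32^{-i}h(r_k)$. Therefore
$$\sigma_s(B_R(y)\times(0,R])\le CR^3\sum_{r_k\le R}\min\big((r_k/R)^2,2^{-i}\big)\le C(1+i)2^{-i}R^3.$$

Apply Carleson's theorem with $q=7/6$ to $g=(f1_{U_{ij}})(\cdot,s)^{12/7}$, and integrate in $s$:
$$\sum_k\int1_{\mathcal F_{ij}}(z,k)\frac{\Phi_k(z)}{h(r_k)}\,d\mu\le C(1+i)2^{-i}\nu(U_{ij}).$$
On $\mathcal F_{ij}$ we have $\nu(Q_{5r_k}(z))\ge2^{j-i-2}h(r_k)$. By (2.5), the sum in the lemma is at most
$$C\sum_{i\ge0}(1+i)2^{-i/2}\sum_{j\in\mathbb Z}2^{-j/2}\min(\|\nu\|,2^j\|\mu\|)<\infty.\qquad∎$$

### 2.3. Conclusion

Suppose $\mathcal P^h(S)>0$. Then some compact $K\subset S$ has $\mathcal P^h(K)>0$. Frostman's lemma, valid for doubling gauges in compact metric spaces [H], gives a nonzero finite measure $\mu$ on $K$ with $\mu(Q_r(z))\le h(r)$.

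Choose $r_0$ and $\mathcal O'\Subset\mathcal O$ so that $Q_{5r_0}(z)\subset\mathcal O'$ for all $z\in K$, and take $f=|\nabla u|1_{\mathcal O'}$. The Sobolev–Poincaré inequality for $W^{1,12/7}\subset L^4$ gives $r_kb(r_k)\le C\Phi_k(z)$.

Put $w_k=\sqrt{r_k/h(r_k)}$. By Lemma 2.3, some $z\in K$ satisfies $\sum_kw_k\xi_k(z)<\infty$.

The sequence $w_k$ is nonincreasing. By Lemma 2.2 and summation by parts, the sums $\sum_{k<n}w_k(C_1\xi_k(z)-\frac12)$ are bounded below. Hence $\sum_kw_k<\infty$, which contradicts (1.2). Theorem A is proved. ∎

## 3. Proof of Theorem B

We borrow three ideas from Scheffer [S1, S2]: an axisymmetric ansatz, the use of the pressure of one field to move the energy of another, and rapid switching in time. The new point is that, apart from viscosity, energy can be moved between prescribed profiles *without loss*.

### 3.1. The ansatz

Use cylindrical coordinates $(\rho,\vartheta,x_3)$. Identify axisymmetric functions and sets with those on the half-plane $\Pi=\{y=(\rho,x_3):\rho>0\}$. The symbol $\Delta$ remains the Laplacian of $\mathbb R^3$.

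Let $\mathcal V$ consist of the meridional fields $\rho^{-1}\nabla^\perp\psi$, where $\psi\in C_c^\infty(\Pi)$ and $\nabla^\perp=(-\partial_3,\partial_\rho)$. They are divergence free in $\mathbb R^3$. For $v\in\mathcal V$ and an axisymmetric function $e\ge|v|^2$, put
$$u=v+\sqrt{e-|v|^2}\,\mathbf e_\vartheta,\qquad p=\mathcal R(u\otimes u). \tag{3.1}$$
Then $\operatorname{div}u=0$ and $|u|^2=e$. The cross terms do not contribute to $p$, because $(v\cdot\nabla)(g\mathbf e_\vartheta)=(v\cdot\nabla g)\mathbf e_\vartheta$ is divergence free for axisymmetric $g$. Thus
$$p=\mathcal R(e\,\mathbf e_\vartheta\otimes\mathbf e_\vartheta)+q[v],\qquad q[v]:=\mathcal R\big(v\otimes v-|v|^2\mathbf e_\vartheta\otimes\mathbf e_\vartheta\big).$$
The map $q$ is quadratic, and it is additive on fields with disjoint supports. Moreover $2|\nabla u|^2-\Delta e=D(e,v)$, where
$$D(e,v)=-2v\cdot\Delta v+D_0(e-|v|^2),\qquad D_0(g)=\frac{|\nabla g|^2}{2g}+\frac{2g}{\rho^2}-\Delta g.$$
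The quotient is taken to be $0$ where $g=0$. On smooth nonnegative functions, $D_0$ is positively homogeneous and, by Cauchy–Schwarz, subadditive.

Inequality (1.1) becomes $\partial_te+\mathcal N(e,v)\le0$, where
$$\mathcal N(e,v)=D(e,v)+v\cdot\nabla\big(e+2\mathcal R(e\,\mathbf e_\vartheta\otimes\mathbf e_\vartheta)\big)+2v\cdot\nabla q[v]. \tag{3.2}$$

A *bump* is a function equal to $\eta(y)\exp(-c/(R^2-|y-y_0|^2))$ on a disc $\{|y-y_0|<R\}\Subset\Pi$ and to zero elsewhere. Here $c>0$, and $\eta$ is smooth and positive on the closed disc. Every bump satisfies
$$D_0(g)\le Cg. \tag{3.3}$$
Indeed, $D_0(g)/g=2\rho^{-2}-\Delta\log g-\frac12|\nabla\log g|^2$. At small distance $\ell$ from the edge, $|\Delta\log g|\le C\ell^{-3}$ while $|\nabla\log g|^2\ge c'\ell^{-4}$. For a fixed disc and $c$, the constant in (3.3) depends only on a bound for $\|\log\eta\|_{C^2}$.

Let $\mathbb D$ be the disc with centre $y_0=(1/2,0)$ and radius $9/20$.

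### 3.2. Pressure gradients span all directions

**Lemma 3.1.** *Let $W\subset\mathbb D$ be open and nonempty. There are $w_1,\dots,w_m\in\mathcal V$ supported in $W$, and $\zeta_1,\dots,\zeta_m\in C_c^\infty(\Pi;\mathbb R^2)$ with $\operatorname{supp}\zeta_l\cap\operatorname{supp}w_l=\emptyset$, such that*
$$\xi=\sum_l(\zeta_l(y)\cdot\xi)\,\nabla^\perp q[w_l](y)\qquad\text{for all }y\in\overline{\mathbb D},\ \xi\in\mathbb R^2.$$

*Proof.* Fix $y\in\overline{\mathbb D}$ and a disc $W'\subset W$ with $y\notin\overline{W'}$. We claim that the vectors $\nabla q[w](y)$, for $w\in\mathcal V$ supported in $W'$, span $\mathbb R^2$.

Suppose $\xi$ is orthogonal to all of them. Regard $y$ as a point $x\in\mathbb R^3$, and $\xi$ as a vector in its meridian plane. Let $\Psi(x')$ be the angular average in $x'$ of $\xi\cdot\nabla_x|x-x'|^{-1}$. It is harmonic off the circle through $x$, and
$$\int\big(w\otimes w-|w|^2\mathbf e_\vartheta\otimes\mathbf e_\vartheta\big):\nabla^2\Psi\,dx'=0$$
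for all such $w$.

Use the stream functions $n^{-1}\rho\chi\sin(n\rho)$ and $n^{-1}\rho\chi\sin(nx_3)$, with $\chi\in C_c^\infty(W')$ arbitrary, and let $n\to\infty$. This gives
$$\partial_3^2\Psi=\rho^{-1}\partial_\rho\Psi=\partial_\rho^2\Psi\quad\text{in }W'.$$
The three terms sum to $\Delta\Psi=0$, so each vanishes. By analyticity, $\partial_3^2\Psi=0$ everywhere off the circle. Since $\Psi$ decays at infinity, it vanishes on the axis. This says that $\xi\cdot(x-x')=0$ for all $x'$ on the axis, so $\xi=0$. The claim follows.

Thus two such fields have linearly independent vectors $\nabla^\perp q$ on a neighbourhood of $y$ disjoint from $\overline{W'}$. Cover $\overline{\mathbb D}$ by finitely many of these neighbourhoods, and multiply the dual bases by a partition of unity. ∎

### 3.3. A lossless move

Fix a bump $g^0$ on the disc with centre $y_0$ and radius $1/10$, with $\int_{\mathbb R^3}g^0=1$. Put $g^\pm(x)=8g^0(2(x\mp\mathbf e_3/4))$. These are bumps of integral $1$, with disjoint supports inside $\mathbb D$.

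**Lemma 3.2.** *Let $g'$ be $g^-$ or $(g^-+g^+)/2$. There are $T,\kappa>0$, a continuous path $G(s)$, $0\le s\le T$, from $g^0$ to $g'$, and a random path $V(s)\in\mathcal V$ on a finite probability space, such that*
$$|V|^2\le G,\qquad D(G,V)\le\kappa G,\qquad \mathbb EV=0,\qquad \partial_sG+2\,\mathbb E\big[V\cdot\nabla q[V]\big]=0. \tag{3.4}$$
*Both paths are supported in $\overline{\mathbb D}$. They are smooth in $(y,s)$, up to the endpoints, on each of two intervals dividing $[0,T]$.*

*Proof.* Let $g_*$ be a bump on $\mathbb D$ with integral $1$ and with $\eta$ a constant multiple of $\rho^{-1}$. Conditions (3.4) are preserved when we reverse $s$ and replace $V$ by $-V$. It therefore suffices to join each $g\in\{g^0,g'\}$ to $g_*$ by a smooth path.

*The flux.* There is a smooth planar field $J$, supported in $\overline{\mathbb D}$, with
$$\operatorname{div}_yJ=\rho(g_*-g),\qquad|\nabla^jJ|\le C_jg_*^{3/4}\quad(j\ge0). \tag{3.5}$$
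To construct it, note that $\gamma_*=\rho g_*$ is a decreasing function of $r=|y-y_0|$. Choose a radial $\gamma\in C_c^\infty(\mathbb D)$ with the same planar integral. The smooth radial field with divergence $\gamma_*-\gamma$ is
$$-\frac{y-y_0}{r^2}\int_r^\infty(\gamma_*-\gamma)(r')\,r'\,dr',$$
and it obeys the bounds in (3.5). The remainder $\gamma-\rho g\in C_c^\infty(\mathbb D)$ has integral zero, so it is the divergence of a field in $C_c^\infty(\mathbb D)$. Let $J$ be the sum of the two fields.

Apply Lemma 3.1 with $W$ the disc of one of the bumps of $g$. Put $a_l=\rho^{-1}\nabla^\perp(\zeta_l\cdot J)\in\mathcal V$. Then $a_l$ and $w_l$ have disjoint supports, and
$$\sum_la_l\cdot\nabla q[w_l]=-\rho^{-1}\operatorname{div}_y\sum_l(\zeta_l\cdot J)\nabla^\perp q[w_l]=g-g_*. \tag{3.6}$$

*The path.* For small $\delta>0$, let $\tau=\delta^3s/m$ run over $[0,\pi/2]$, and put
$$G=g\cos^2\tau+g_*\sin^2\tau,\qquad A_l=\delta\sin(2\tau)\,a_l.$$
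Choose $l$ uniformly in $\{1,\dots,m\}$. Given $l$, let $V$ be $A_l+\delta w_l$, $A_l-\delta w_l$ or $-A_l$, with probabilities $\frac14,\frac14,\frac12$. Then $\mathbb EV=0$. Since $q[A_l\pm\delta w_l]=q[A_l]+\delta^2q[w_l]$, (3.6) gives
$$2\,\mathbb E\big[V\cdot\nabla q[V]\big]=\frac{\delta^2}m\sum_lA_l\cdot\nabla q[w_l]=\frac{\delta^3}m\sin(2\tau)(g-g_*)=-\partial_sG.$$

*The bounds.* With $\iota\in\{0,1\}$ according to the outcome,
$$G-|V|^2=\cos^2\tau\,\big(g-\iota\delta^2|w_l|^2\big)+\sin^2\tau\,\big(g_*-\iota\delta^2|w_l|^2-4\delta^2\cos^2\tau\,|a_l|^2\big).$$
Both $g$ and $g_*$ are bounded below on $\operatorname{supp}w_l$. By (3.5), $|a_l|^2/g_*$ is smooth on $\overline{\mathbb D}$. For small $\delta$, each bracket is therefore a bump or a sum of two bumps, and (3.3) holds uniformly in $\tau$.

It follows that $|V|^2\le G$ and $D_0(G-|V|^2)\le CG$. Finally,
$$|V\cdot\Delta V|\le C\big(g_*\sin^2\tau+\min(g,g_*)\big)\le CG.\qquad∎$$

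### 3.4. The averaged cascade

Normalize $h(1)=1$. Put $r_k=2^{-k}$, and let $N_k$ be the largest power of $2$ not exceeding $1/h(r_k)$. Then $N_0=1$ and $N_{k+1}/N_k\in\{1,2\}$. Since (1.2) fails,
$$\sum_k\sqrt{N_kr_k}<\infty.$$

Define families $\mathcal I_k$ of $N_k$ closed intervals of length $r_k$ on the $x_3$-axis. Start with $[0,1]$. If $N_{k+1}=2N_k$, keep both halves of each interval. Otherwise keep the lower half. Let $\mathcal C$ be the limiting Cantor set. Its natural measure gives mass $1/N_k\le2h(r_k)$ to each interval of $\mathcal I_k$, hence mass at most $Ch(r)$ to any ball of radius $r$. Therefore
$$\mathcal P^h(\mathcal C\times\{t\})>0\quad\text{for every }t. \tag{3.7}$$

For $I\in\mathcal I_k$ with midpoint $x_I$, write $f_I(x)=f((x-x_I)/r_k)$. The corresponding copies of $\overline{\mathbb D}$ are disjoint. Their union $Z_k$ is a compact subset of $B_2$ that avoids the axis.

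At stage $k$ we use the move of Lemma 3.2 with target $(g^-+g^+)/2$ if $N_{k+1}=2N_k$, and target $g^-$ otherwise. Denote its duration by $T_k$. Only two moves occur, so the $T_k$ are bounded and one constant $\kappa$ serves for all $k$. Put
$$M_k=1+\frac\kappa2\sum_{j\ge k}T_j\sqrt{N_jr_j},\qquad \alpha(s)=\frac{M_k}{\sqrt{N_kr_k^3}}-\frac{\kappa s}{2r_k}\quad(0\le s\le T_k).$$
Then $\alpha\ge\alpha(T_k)=M_{k+1}/\sqrt{N_kr_k^3}\ge1/r_k$.

Define physical time by $ds/dt=\alpha/r_k$, starting from $t_0=0$. Stage $k$ occupies an interval $[t_k,t_{k+1}]$ of length at most $T_kr_k^2$, so $t_k\uparrow T_*<\infty$. On this interval,
$$\frac{d}{dt}\alpha^2=-\kappa r_k^{-2}\alpha^2. \tag{3.8}$$

We add a background. Let $\chi(x)=\exp(-1/(4-|x|^2))$ in $B_2$ and $\chi=0$ outside. Put $\beta=\exp(-\Lambda t)\rho^2\chi^2$. With primes denoting radial derivatives,
$$D_0(\beta)=-2\beta\,\frac{\chi''+4\chi'/|x|}{\chi}\le C\beta.$$
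Fix $\Lambda$ so large that $\partial_t\beta+D_0(\beta)\le-\beta$.

On stage $k$ define
$$\bar e=\beta+\alpha^2\sum_{I\in\mathcal I_k}G(s)_I,\qquad \bar v=\alpha\sum_{I\in\mathcal I_k}V^I(s)_I,$$
where the $V^I$ are independent copies of $V$. Then $\bar e-|\bar v|^2\ge\beta$. The function $\bar e$ is deterministic. It is continuous across stages, since both adjacent definitions give
$$\bar e(t_k)=\beta+\frac{M_k^2}{N_kr_k^3}\sum_{I\in\mathcal I_k}g^0_I. \tag{3.9}$$

Take expectations in (3.2). The term linear in $\bar v$ vanishes. By independence, so do the terms $V^I_I\cdot\nabla q[V^{I'}_{I'}]$ with $I\ne I'$. By (3.4), the remaining cubic terms cancel $\alpha^2\sum_I\partial_tG_I$. Subadditivity gives
$$D(\bar e,\bar v)\le D_0(\beta)+\kappa r_k^{-2}\alpha^2\sum_IG_I,$$
and the last term is cancelled by (3.8). Hence
$$\partial_t\bar e+\mathbb E\,\mathcal N(\bar e,\bar v)\le-\beta. \tag{3.10}$$

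### 3.5. Replacing the average by fast switching

Let $[t',t'']$ be one of the two smooth pieces of stage $k$. Realize the finite probability space as a partition of $[0,1)$ into intervals. Then $\bar v=\bar v(x,t,\lambda)$ is a step function of $\lambda$, which we extend periodically. Define
$$\Theta(x,t,\lambda)=\int_0^\lambda\big(\mathbb E\,\mathcal N(\bar e,\bar v)-\mathcal N(\bar e,\bar v(\lambda'))\big)\,d\lambda'.$$
This function is smooth in $(x,t)$ and supported in $Z_k$. In $\lambda$ it is Lipschitz and periodic, and it vanishes at the integers.

Choose $\varepsilon$ with $(t''-t')/\varepsilon\in\mathbb N$. With $\lambda=(t-t')/\varepsilon$, set
$$e=\bar e+\varepsilon\Theta(x,t,\lambda),\qquad v=\bar v(x,t,\lambda).$$
On $Z_k\times[t',t'']$, $\beta$ has a positive lower bound. So for small $\varepsilon$ we have $e-|v|^2\ge\beta/2$. Away from finitely many switching times, (3.10) then gives
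$$\partial_te+\mathcal N(e,v)=\partial_t\bar e+\mathbb E\,\mathcal N(\bar e,\bar v)+O(\varepsilon)1_{Z_k}\le0.$$
The nonlocal pressure error is also supported in $Z_k$, because it is multiplied by $v$.

Do this on every piece, each with its own $\varepsilon$. Since $e=\bar e$ at the endpoints, $e$ is locally Lipschitz in $t\in[0,T_*)$.

Define $(u,p)$ by (3.1). Near $Z_k$ the radicand is positive. Off $Z_k$ we have $u=\exp(-\Lambda t/2)\chi(x)(-x_2,x_1,0)$. Hence $u(\cdot,t)\in C_c^\infty$, and (1.1) holds in distributions for $0<t<T_*$.

Integrating (1.1) gives $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ up to $T_*$, and so $p\in L^{5/3}$. Extend both by zero to $t\ge T_*$.

By (3.9) and continuity of $e$, we have $|u|\ge c/r_k$ on a set of positive measure within parabolic distance $Cr_k$ of any given point of $\mathcal C\times\{T_*\}$. All these points are therefore singular, and (3.7) proves Theorem B. ∎

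## 4. A pressure-free criterion below $L^2$

Vasseur and Yang [VY] pointed out that their endpoint would follow from a pressure-free criterion involving only $\nabla u\in L^q$ for some $q<2$. The obstacle is that the nonlinearity is then not controlled in $L^1_t$. We overcome it by splitting off a harmonic gradient, whose self-interaction is an exact gradient. We use Wolf's local pressure projection [W] and an iteration over radii as in [GP, HWZ].

From now on $u$ is a suitable weak solution, taken weakly continuous in time, and $\omega=\operatorname{curl}u$.

**Proposition 4.1.** *There are absolute constants $\varepsilon_0>0$ and $C_j$ with the following property. Let $(u,p)$ be a suitable weak solution near $\overline{Q_4}$, and put $N(t)=\|u(t)\|_{W^{1,15/8}(B_4)}$. If $\|N\|_{L^{5/3}(-16,16)}\le\varepsilon\le\varepsilon_0$, then every point of $Q_1$ is regular, and $|\nabla^j\omega|\le C_j$ in $Q_{1/4}$ for all $j\ge0$.*

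*Proof.* **Step 1: decomposition.** For $3\le R\le4$, let $\mathcal S_Rf$ be the mean-zero pressure in the Stokes problem
$$-\Delta w+\nabla\mathcal S_Rf=f,\qquad \operatorname{div}w=0,\qquad w|_{\partial B_R}=0.$$
For $1<q<\infty$, the Stokes estimates [Ga, Theorem IV.6.1] give
$$\|\mathcal S_Rf\|_{L^q}\le C\|f\|_{W^{-1,q}},\qquad\|\nabla\mathcal S_Rf\|_{L^q}\le C\|f\|_{L^q}.$$
The operator $\nabla\mathcal S_R$ fixes gradients, and $\mathcal S_Rf$ is harmonic if $\operatorname{div}f=0$. Put
$$H=\nabla\mathcal S_Ru,\qquad v=v_R=u-H,$$
$$F=v\otimes v+v\otimes H+H\otimes v,\qquad\pi=\mathcal S_R(\Delta u-\operatorname{div}F).$$
The momentum equation reads $\partial_tu+\nabla(p+|H|^2/2)=\Delta u-\operatorname{div}F$. Applying $\nabla\mathcal S_R$ gives
$$\partial_tH+\nabla(p+|H|^2/2)=\nabla\pi.$$
Thus $(H,p-\pi)$ solves the Navier–Stokes equations. Since $H$ is harmonic in $x$, it belongs locally to $W^{1,1}_tC^j_x$ for every $j$.

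We may therefore compute $\partial_t(u\cdot H)$ and $\partial_t|H|^2$ from the equations. Combining them with (1.1) gives the relative energy inequality
$$\partial_t|v|^2-\Delta|v|^2+2|\nabla v|^2+\operatorname{div}\big(|v|^2(v+H)+2\pi v\big)+2(v\cdot\nabla H)\cdot v\le0. \tag{4.1}$$
We also have
$$-\Delta\pi=\partial_i\partial_jF_{ij}. \tag{4.2}$$

**Step 2: $v$ has small energy.** Let $Y(R)=\operatorname{ess\,sup}_{|t|<R^2}\|v_R\|_{L^2(B_R)}$. This is a bounded function of $R$. Since $W^{1,15/8}\subset L^5$, we have, with norms on $B_R$,
$$\|v\|_5+\|H\|_5\le CN,\qquad\|v\|_{5/2}\le CY(R)^{2/3}N^{1/3},\qquad\|\pi\|_{5/3}\le CN(1+\|v\|_{5/2}).$$
For $3\le s<R$, harmonicity gives $\|\nabla H\|_{L^5(B_{(R+s)/2})}\le CN/(R-s)$. Test (4.1) with a cutoff equal to $1$ on $Q_s$ and supported in $Q_{(R+s)/2}$:
$$\begin{aligned}\operatorname*{ess\,sup}_{|t|<s^2}\int_{B_s}|v_R|^2+\int_{Q_s}|\nabla v_R|^2&\le\frac C{(R-s)^2}\int_{-R^2}^{R^2}\big((1+N)\|v\|_{5/2}^2+N\|v\|_{5/2}\big)dt\\&\le\frac{C\varepsilon^{2/3}}{(R-s)^2}\big(1+Y(R)^{4/3}\big).\end{aligned} \tag{4.3}$$
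Since $H$ is a gradient, $v_s=v_R-\nabla\mathcal S_sv_R$ on $B_s$. So the left side of (4.3) controls $Y(s)^2$, and Young's inequality gives
$$Y(s)^2\le\tfrac12Y(R)^2+C\varepsilon^{2/3}(R-s)^{-6}.$$
The standard iteration lemma [Gi, Lemma 6.1] yields $Y(7/2)\le C\varepsilon^{1/3}$.

Fix $R=7/2$ from now on. Then $\|H(t)\|_{C^j(B_3)}\le C_jN(t)$. By (4.3) with $s=3$, we get $\|F\|_{L^1_tL^2_x(Q_3)}\le C\varepsilon^{2/3}$. Interior estimates for (4.2), together with the bound on $\|\pi\|_{5/3}$, now give
$$\|v\|_{L^\infty_tL^2_x(Q_3)}+\|\nabla v\|_{L^2(Q_3)}+\int_{-9}^9\|\pi\|_{L^2(B_{5/2})}dt\le C\varepsilon^{1/3}. \tag{4.4}$$

**Step 3: decay along the flow of $H$.** Let $z_0=(x_0,t_0)\in Q_1$. Solve $\gamma'=H(\gamma,t)$ with $\gamma(t_0)=x_0$. Then $|\gamma-x_0|\le C\varepsilon\le1/2$.

In the coordinates $(x-\gamma(t),t-t_0)$, both (4.1) and (4.2) hold with $H$ replaced by $\tilde H=H-\gamma'$. In these coordinates,
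$$\int_{-1}^1\sup_{B_1}\big(|\nabla\tilde H|+|\tilde H|/|x|\big)\,dt\le C\varepsilon,$$
and this bound persists under Navier–Stokes rescaling to smaller radii. Still in these coordinates, put
$$a(r)^2=\frac1r\operatorname*{ess\,sup}_{I_r}\int_{B_r}|v|^2+\frac1r\int_{Q_r}|\nabla v|^2,$$
and define $P(r)$ as in §2.1 with $\pi$ in place of $p$.

Split $\pi$ into $\mathcal R(F1_{B_r})$ and a harmonic function, with $F$ formed from $\tilde H$. Test (4.1) with the function $\phi$ of Lemma 2.1. As in that lemma, with the right sides evaluated at $r\le1$,
$$P(\theta r)\le C\theta P+C_\theta(a^2+\varepsilon a),\qquad a(\theta r)^2\le C\theta^2a^2+C_\theta(a^3+aP+\varepsilon a^2).$$
For suitable absolute $\theta$ and $L$, the quantity $E=a+LP$ therefore satisfies
$$E(\theta r)\le\tfrac12E+C\big(E^{3/2}+E^2+\varepsilon^{1/2}E\big).$$
By (4.4), $E(1)\le C\varepsilon^{1/3}$. For small $\varepsilon$, iteration gives an absolute $\kappa>0$ with
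$$a(r)\le C\varepsilon^{1/3}r^\kappa\qquad(0<r\le1). \tag{4.5}$$

Because $u\in L^\infty_tL^2_x$, both $H$ and $\nabla H$ are bounded on $Q_3$, though not by absolute constants. In particular $\gamma$ is Lipschitz, so for small $r$ the moving cylinder of radius $r$ contains $Q_{r/2}(z_0)$. Then (4.5) and the CKN criterion show that $z_0$ is regular. By Serrin's theorem [Se], all spatial derivatives of $u$ are locally bounded in $Q_1$.

By (4.5) and weak continuity in time,
$$\int_{B_r(x_0)}|v(t_0)|^2\le C\varepsilon^{2/3}r^{1+2\kappa}\qquad(z_0\in Q_1,\ r\le1).$$
Thus the Newtonian potential $U$ of $|v(t)|^21_{B_1}$ is at most $C\varepsilon^{2/3}$ in $B_1$. Testing $-\Delta U=|v|^2$ with $g^2/U$ gives
$$\int|v(t)|^2g^2\le C\varepsilon^{2/3}\int|\nabla g|^2\qquad(g\in H^1_0(B_1),\ |t|<1). \tag{4.6}$$

**Step 4: absolute bounds.** In the original coordinates,
$$\partial_t\omega-\Delta\omega+H\cdot\nabla\omega=\omega\cdot\nabla H+\operatorname{curl}(v\times\omega).$$
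We use shrinking cutoffs, as in [T]. Put $\sigma(t)=\int_{-1}^t\|H\|_{L^\infty(B_1)}ds\le1/8$, and
$$\Omega_\lambda=\{|x|+\sigma(t)<\lambda,\ -\lambda<t<1/2\}.$$
For $1/2<\lambda'<\lambda<1$, choose a cutoff between $\Omega_{\lambda'}$ and $\Omega_\lambda$ of the form $\phi=\phi_1(|x|+\sigma(t))\phi_2(t)$, with $\phi_1$ nonincreasing. Then $\partial_t\phi+H\cdot\nabla\phi\le C$.

The energy estimate for $y=\|\phi\nabla^j\omega\|_2^2$ is
$$y'+\|\phi\nabla^{j+1}\omega\|_2^2\le C\|\nabla^j\omega\|^2_{L^2(\operatorname{supp}\phi)}+C_jN\sum_{i\le j}\|\phi\nabla^i\omega\|_2^2+C\|\phi\nabla^j(v\times\omega)\|_2^2.$$
We show by induction that $\omega$ has an absolute bound in $L^\infty_tH^j_x\cap L^2_tH^{j+1}_x$ on $\Omega_{\lambda_j}$, for some $\lambda_j>1/2$.

For $j=0$, (4.6) lets us absorb the last term. Gronwall's inequality and (4.4) give the claim.

For $j\ge1$, the induction hypothesis and interior div–curl estimates bound $v$ in $L^2_tH^{j+1}_x$ on a slightly smaller region. Support $\phi$ there. We have $\|\phi\,v\,\nabla^j\omega\|_2\le\|v\|_\infty y^{1/2}$. For $1\le i\le j$,
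$$\|\phi\,\nabla^iv\,\nabla^{j-i}\omega\|_2\le\|\nabla^iv\|_3\|\phi\nabla^{j-i}\omega\|_6\le C_j\|v\|_{H^{j+1}}(1+y^{1/2}).$$
The last term of the energy estimate is thus at most $C_j\|v\|_{H^{j+1}}^2(1+y)$, and Gronwall's inequality completes the induction. Since $Q_{1/4}\subset\Omega_{1/2}$, Sobolev embedding finishes the proof. ∎

## 5. Proofs of Theorems C and D

### 5.1. Moving frames

Following Vasseur [V], we rescale along the mollified flow. Fix a compact set $K$ and an open set $\mathcal O'$ with $K\subset\mathcal O'\Subset\mathcal O$. Put $f=|\nabla u|1_{\mathcal O'}$ and $q=15/8$.

Let $\varphi\in C_c^\infty(B_1)$ be a radial mollifier, and let $u_r=\varphi_r*u$ be the spatial mollification at scale $r$. For $z=(x,t)\in K$, let $X(s)=X_r(s;z)$ solve
$$X'=u_r(X,s),\qquad X(t)=x.$$
Since $|u_r|\le C_ur^{-3/2}$, we have $|X-x|\le C_ur^{1/2}$ for $|s-t|\le17r^2$. So there is $r_0>0$ such that all sets used below lie in $\mathcal O'$ when $r\le r_0$. The mollified momentum equation gives $X''\in L^{3/2}$.

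With $s=t+r^2\tau$, define
$$\tilde u(y,\tau)=r\big(u(X(s)+ry,s)-X'(s)\big),\qquad\tilde p(y,\tau)=r^2\big(p(X(s)+ry,s)+rX''(s)\cdot y\big).$$
This is a suitable weak solution. Its local energy inequality is the relative energy inequality (4.1) for the solution $H=X'(s)$, written in the moving frame.

Since $\int\tilde u\varphi\,dy=0$, Poincaré's inequality applies to $\tilde u$. Put
$$F_r(z)=r^{2q-5}\int_{t-16r^2}^{t+16r^2}\int_{B_{4r}(X_r(s;z))}f^q\,dx'\,ds=\int_{Q_4}|\nabla\tilde u|^q.$$
Apply Proposition 4.1, followed by interior estimates for $\Delta\nabla\tilde u=-\nabla\operatorname{curl}\tilde\omega$. We obtain an absolute $\varepsilon_1>0$ such that
$$F_r(z)\le\varepsilon_1\ \Longrightarrow\ z\notin S\ \text{ and }\ |\nabla^nu(z)|\le C_n\big(r^{-n-1}+r^{1-n}\mathcal Mf(z)\big). \tag{5.1}$$
Here $\mathcal M$ is the spatial maximal function.

### 5.2. Proof of Theorem C

Let $\Sigma_r=\{z\in K:F_r(z)>\varepsilon_1\}$. For a small absolute $\delta$, the region where $f\le\delta r^{-2}$ contributes at most $\varepsilon_1/2$ to $F_r$.

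For fixed $(y,\tau)$, the map $z\mapsto(X_r(t+r^2\tau;z)+ry,\ t+r^2\tau)$ is injective and preserves measure, because $\operatorname{div}u_r=0$. Chebyshev's inequality therefore gives
$$|\Sigma_r|\le Cr^{2q}\int_{\{f>\delta r^{-2}\}}f^q.$$
Put $r_k=2^{-k}r_0$. Since $q<2$,
$$\sum_kr_k^{-4}|\Sigma_{r_k}|\le C\int f^q\sum_{r_k^{-2}<f/\delta}r_k^{2q-4}\le C\int f^2.$$
For almost every $z\in K$ there is thus a largest $r_k$ with $z\notin\Sigma_{r_k}$. Call it $\varrho(z)$. If $\varrho(z)=r_{k+1}$, then $z\in\Sigma_{r_k}$. Hence
$$\int_K\varrho^{-4}\le r_0^{-4}|K|+C\int f^2.$$
By (5.1) and Young's inequality, $|\nabla^nu|^{4/(n+1)}\le C_n(\varrho^{-4}+(\mathcal Mf)^2)$. The maximal theorem gives
$$\int_K|\nabla^nu|^{4/(n+1)}\le C_n\Big(\int_{\mathcal O'}|\nabla u|^2+r_0^{-4}|K|\Big).$$
By [CKN], almost every time slice contains no singular point. So for $n=2$ the classical derivative is also the distributional one. ∎

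For a suitable Leray–Hopf solution on $\mathbb R^3\times(0,\infty)$ and $K\subset\{t\ge t_0\}$, one can take $r_0=\sqrt{t_0}/5$. The right side is then at most $C_n(\|u_0\|_2^2+t_0^{-2}|K|)$.

### 5.3. Proof of Theorem D

Locally $u\in L^{10/3}$ and $u\cdot\nabla u\in L^{5/4}$. The pressure equation then gives $\nabla p\in L^{5/4}_{\rm loc}$. Hence
$$\mathcal G=|\nabla u|^2+|u|^{10/3}+|u\cdot\nabla u+\nabla p|^{5/4}\in L^1(\mathcal O').$$
Let $R$ be small and put $r=R^{25/23}$. Suppose that $z=(x,t)\in K$ satisfies $\int_{Q_{5R}(z)}\mathcal G\le\delta r$, where $\delta<1$ is a small absolute constant. We show that $z$ is regular.

Let $m(s)=u_R(x,s)$ and $I=(t-25R^2,t+25R^2)$. By the momentum equation and Hölder's inequality,
$$\begin{aligned}\sup_I|m|&\le\frac1{|I|}\int_I|m|+\int_I|m'|\\&\le C\big((R^{-5}\delta r)^{3/10}+R^{-2}(\delta r)^{4/5}+R^{-3/2}(\delta r)^{1/2}\big)\\&\le C\delta^{3/10}R^{-27/23}=C\delta^{3/10}R/r^2.\end{aligned}$$
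As long as $|X_r(s;z)-x|\le R$, the Sobolev–Poincaré inequality gives
$$|u_r(X_r,s)-m(s)|\le Cr^{-1/2}\|u-m\|_{L^6(B_{5R}(x))}\le Cr^{-1/2}\|\nabla u\|_{L^2(B_{5R}(x))}.$$
By a continuity argument, for $|s-t|\le16r^2$,
$$|X_r(s;z)-x|\le C\delta^{3/10}R+C\delta^{1/2}r<R.$$
The moving cylinder in $F_r(z)$ thus lies in $Q_{5R}(z)$. Hölder's inequality gives $F_r(z)\le C\delta^{q/2}\le\varepsilon_1$, so $z$ is regular by (5.1).

Every $z\in S\cap K$ therefore satisfies $\int_{Q_{5R}(z)}\mathcal G>\delta R^{25/23}$. A disjoint family of such cylinders has at most $C_uR^{-25/23}$ members. Doubling the radii in a maximal family gives a cover of $S\cap K$. ∎
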